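# Sharpness of the phase transition for random connection models with unbounded weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove subcritical sharpness for every weight-dependent random connection model without long edges, in every dimension $d\ge2$. In particular, the Poisson–Boolean model is sharp for every radius law with a finite $d$-th moment. Its mean cluster size is finite throughout the subcritical phase exactly when the $2d$-th moment is finite. For general connection functions, we also prove the strong sharpness theorem of Chebunin and Last under a strictly weaker hypothesis.

## 1. Introduction

The stationary marked random connection model (RCM) $G_t$ has as vertices a Poisson process on $\mathbb R^d\times\mathbb M$ with intensity $t\,dx\,Q(da)$, where $Q$ is a probability measure. Pairs are joined independently, according to a symmetric, translation invariant connection function $\varphi$.

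Let $\mathscr C_a$ be the cluster of an added vertex $(0,a)$, and let $\mathscr C$ be this cluster when $a$ has law $Q$. Write $B_r(x)$ for open balls and $B_r=B_r(0)$. Define

$$
\begin{aligned}
t_c&=\sup\{t:\mathbb P_t(|\mathscr C|=\infty)=0\},&
t_T&=\sup\{t:\operatorname{ess\,sup}_a\mathbb E_t|\mathscr C_a|<\infty\},\\
\bar t_T&=\sup\{t:\mathbb E_t|\mathscr C|<\infty\},&
\hat t&=\sup\{t:\lim_{r\to\infty}\mathbb P_t(B_r\leftrightarrow B_{2r}^c)=0\}.
\end{aligned}
$$

The last three are at most $t_c$. Sharpness means equality.

### Known results

Let $d_\varphi(a,b)=\int\varphi((0,a),(x,b))\,dx$ and $D^*=\operatorname{ess\,sup}_a\int d_\varphi(a,b)\,Q(db)$. As in [CL], let $t^nd_\varphi^{[n]}(a,b)\,Q(db)$ be the mean number of $n$-step paths from $(0,a)$ to a vertex with mark in $db$ that have no chord between Poisson vertices. Thus $d^{[1]}_\varphi=d_\varphi$.

Chebunin and Last [CL], extending [CD], proved $t_T=t_c$, divergence of the mean cluster size at $t_c$, and mean-field bounds, under the assumption

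$$D^*<\infty\quad\text{and}\quad d_\varphi^{[n]}\text{ is essentially bounded for some }n.\tag{1}$$

See also [CK] for weighted models under a reach condition. If mean degrees are unbounded, then $t_T=0$, and the relevant thresholds are $\bar t_T$ and $\hat t$. Chebunin and Last pose the problem of weakening their hypothesis, and single out the Boolean model with unbounded radius $R$. For that model, $\hat t=t_c$ was known in these cases:

* $d=2$ and $\mathbb ER^2<\infty$ (Ahlberg, Tassion and Teixeira [ATT]);
* $\mathbb ER^{5d-3}<\infty$ (Duminil-Copin, Raoufi and Tassion [DRT]);
* exact power laws, outside an unspecified countable set of exponents (Dembin and Tassion [DT]).

A *weight-dependent* RCM has marks in $[1,\infty)$ with $Q((a,\infty))=a^{-d}$. It joins $(x,a)$ and $(y,b)$ with probability $\varphi(|x-y|,a,b)$, which is nonincreasing in the distance, symmetric and nondecreasing in the marks, and satisfies $\iint d_\varphi\,dQ\,dQ<\infty$. The choice of $Q$ is only a normalisation, since any real weight is a nondecreasing function of such a mark. The class includes the Boolean and soft Boolean models and continuum scale-free percolation.

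Let $\varepsilon(r)$ be the probability that $G_1$ has an edge longer than $r$ with an endpoint in $B_r$. Jacob, Jahnel and Lüchtrath [JJL] showed that $\hat t>0$ if and only if

$$\varepsilon(r)\to0\quad\text{as }r\to\infty.\tag{L}$$

They ask whether $0<\hat t<t_c$ can occur.

### New results

**Theorem 1.** *Consider a weight-dependent RCM in dimension $d\ge2$ satisfying (L), and let $t<t_c$.*

*(a) $\mathbb P_t(B_r\leftrightarrow B_{2r}^c)\to0$ as $r\to\infty$. Thus $\hat t=t_c$.*

*(b) If $\alpha>0$ and $\int_1^\infty r^{\alpha-1}\varepsilon(r)\,dr<\infty$, then $\mathbb E_t(\operatorname{diam}\mathscr C)^\alpha$ and $\mathbb E_t|\mathscr C|^{\alpha/d}$ are finite. For $\alpha=d$ this gives $\bar t_T=t_c$.*

So $0<\hat t<t_c$ never occurs for weight-dependent models in dimension $d\ge2$.

**Corollary 2.** *Consider the Poisson–Boolean model in dimension $d\ge2$ with radius $R>0$.*

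*(a) If $\mathbb ER^d<\infty$, then $\hat t=t_c$.*

*(b) If $\mathbb ER^{2d}<\infty$, then $\bar t_T=t_c$ and $\mathbb E_{t_c}|\mathscr C|=\infty$.*

Both moment conditions are optimal. Without the first, the balls cover space. Without the second, the mean cluster size is infinite for all $t>0$ [GT, Theorem 2].

The next result needs neither isotropy nor monotonicity.

**Theorem 3.** *Consider any stationary marked RCM with $D^*<\infty$. Suppose that for some $n$,*

$$\lim_{K\to\infty}\operatorname{ess\,sup}_a\int\big(d_\varphi^{[n]}(a,b)-K\big)_+Q(db)=0.\tag{2}$$

*Then $t_T=t_c$. If $t_c<\infty$, there is $c>0$ such that $\mathbb E_t|\mathscr C|\ge c/(t_c-t)$ just below $t_c$ and $\mathbb P_t(|\mathscr C|=\infty)\ge c(t-t_c)$ just above $t_c$. In particular $\mathbb E_{t_c}|\mathscr C|=\infty$.*

Clearly (1) implies (2). For weight-dependent models, $D^*<\infty$ alone implies (2) with $n=1$, because $\sup_a d_\varphi(a,\cdot)$ is integrable by monotone convergence. Hence $t_T\in\{0,t_c\}$ for these models.

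The improvement over (1) is strict. Take $\varphi=\frac12\mathbf 1\{|x-y|\le R\wedge R'\}$ with $\mathbb P(R>r)\sim r^{-d}(\log r)^{-2}$. Then $D^*<\infty$, but $d_\varphi^{[n]}\ge c_nr^d(\log r)^{-2(n-1)}$ when both radii exceed a large $r$.

### Method

The proof of Theorem 1 has three main ingredients.

1. A two-point version of Menshikov's pivotal argument [Me] turns polynomially small connection probabilities into logarithmically small ones.
2. A renormalisation of Grimmett–Marstrand type [GM] shows that such probabilities force percolation. As in [DT], we truncate the weights and build seeds from heavy vertices. Our seeds have no symmetry, and we steer them by slowly twisting space. This avoids the sharp-threshold inequality that required a change of tail exponent in [DT].
3. The resulting bound on truncated models shows that every large annulus is blocked with probability bounded below, and this suffices.

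## 2. Tools

Distances between vertices refer to their locations. For a finite set $F$ of vertices, put $\bar\varphi_F(v)=\prod_{u\in F}(1-\varphi(u,v))$. We use the Mecke equation and the Margulis–Russo formula [LP, Chapters 4 and 19], together with three standard facts.

**Exploration.** Reveal the neighbours of $F$ in some region. The unrevealed vertices then form a Poisson process whose intensity in that region is multiplied by $\bar\varphi_F$, and unexamined pairs remain independent. This is Poisson thinning, and it can be iterated; compare [CL, Proposition 5.1].

**Harris and BK.** For finite intensity measures, the Harris inequality and the BK inequality (for disjoint sets of Poisson vertices) hold for events preserved by adding vertices. Edges between added vertices are conditioned on.

To see this, realise the model as site percolation with parameter $1/M$ on an RCM $\Gamma$ of $M$ times the intensity, and apply the classical inequalities given $\Gamma$. Two independent such thinnings share a vertex with probability $O(1/M)$. Hence $\mathbb E[\mathbb P(E\mid\Gamma)\mathbb P(E'\mid\Gamma)]\to\mathbb P(E)\mathbb P(E')$ as $M\to\infty$.

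**Deformation.** For a weight-dependent model and $\lambda>1$, put $\varphi^+(r,a,b)=\varphi(r/\lambda,a,b)$. By scaling, $\varphi^+$ has critical intensity $\lambda^{-d}t_c$. Let $\Phi$ be a $\lambda$-Lipschitz volume-preserving bijection, or a dilation by a factor in $[1,\lambda]$. The image of $G_t$ under $\Phi$, including any added vertices, can be coupled as a subgraph of the $\varphi^+$-model of intensity $t$. Indeed, the intensity does not increase, and $\varphi^+(|\Phi x-\Phi y|,a,b)\ge\varphi(|x-y|,a,b)$.

Write $\tau_t(x,y)$ for the probability that two added vertices $x,y$ are connected.

**Lemma 4.** *Let $n\ge2$ be an integer and $D,h>0$. Consider an RCM with finite intensity measure $t\nu$ whose connection function vanishes at distances at least $D/n$. Suppose that $\tau_{te^h}(u,v)\le n^{-2}$ whenever $|u-v|\ge D/n$. Then $\tau_t(x,y)\le e^{-hn/4}$ whenever $|x-y|\ge D$.*

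*Proof.* Work at an intensity $\sigma\le te^h$ and put $\tau=\tau_\sigma(x,y)$. On $\{x\leftrightarrow y\}$, list in order the vertices $u_1,\dots,u_N$ that separate $x$ from $y$. Set $u_0=x$ and $u_{N+1}=y$. The Russo and Mecke formulas give

$$I:=\mathbb E[N;\,x\leftrightarrow y]=\sigma\,\partial_\sigma\tau .$$

We claim that for each $i\ge0$,

$$\mathbb P\big(x\leftrightarrow y,\ N\ge i,\ |u_{i+1}-u_i|\ge D/n\big)\le n^{-2}(I+\tau).\tag{3}$$

Fix added vertices $u,v$ with $|u-v|\ge D/n$. Here $u=x$ if $i=0$, and $v=y$ is allowed. Let $E$ be the event that $x\leftrightarrow y$, $u=u_i$ and $v\in\{u_{i+1},\dots,u_{N+1}\}$.

Delete $u$ and $v$, and let $K_x,K_y$ be the components of $x,y$ in what remains. The component of a deleted vertex is empty. Then $E$ holds exactly when $u\leftrightarrow v$ off $K_x\cup K_y$ and the following conditions hold:

* $K_x$ and $K_y$ are disjoint;
* if $u\ne x$, then $u$ is adjacent to $K_x$, $v$ is not, and exactly $i-1$ vertices separate $x$ from $u$ in $K_x\cup\{u\}$;
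* if $v\ne y$, then $v$ is adjacent to $K_y$ and $u$ is not.

Condition on the graph induced on $K_x\cup K_y\cup\{u,v\}$, which determines these three conditions. The remaining vertices form an RCM of smaller intensity. So the conditional probability $\pi$ of $u\leftrightarrow v$ off $K_x\cup K_y$ is at most $n^{-2}$.

If $E$ holds and $v=u_{i+1}$, Menger's theorem gives two internally disjoint such connections. By BK, this has conditional probability at most $\pi^2\le n^{-2}\pi$. Hence $\mathbb P(E,\,v=u_{i+1})\le n^{-2}\mathbb P(E)$. In any configuration at most $N+1$ pairs $(u,v)$ satisfy $E$, so summing over $u,v$ by Mecke proves (3).

If $x\leftrightarrow y$ and $N<n$, the event in (3) occurs for some $i<n$. Using Markov's inequality for $N\ge n$, we get

$$\tau\le I/n+(I+\tau)/n .$$

Thus $\sigma\partial_\sigma\tau\ge n\tau/4$. Integrate from $t$ to $te^h$. ∎

**Lemma 5.** *Consider a weight-dependent model satisfying (L).*

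*(i) The probability that $G_t$ has an edge longer than $r$ with an endpoint in $B_{Mr}$ is at most $C(t,M)\,\varepsilon(r)$.*

*(ii) The following quantity is bounded over $\ell>0$:*
$$m(\ell):=|B_\ell|\int_{|x|>\ell}\iint_{a,b\le\ell}\varphi(|x|,a,b)\,Q(da)Q(db)\,dx .$$

*Proof.* (i) Colour the vertices uniformly with at least $\max(2,2t)$ colours. Every edge lies within two colour classes, whose total intensity is at most 1. Now cover $B_{Mr}$ by balls of radius $r$.

(ii) By integrability it suffices to consider large $\ell$. Work in $G_1$. Let $g_\ell$ be the mean number of neighbours of $(0,\ell)$ that have mark at most $\ell$ and lie at distance more than $\ell$. With probability $c=1-e^{-|B_1|}$, the ball $B_\ell$ contains a vertex of mark above $\ell$. By monotonicity, $\varepsilon(\ell)\ge c(1-e^{-g_\ell})$. So $g_\ell\le1$ for large $\ell$.

Let $N$ count ordered adjacent pairs $(u,v)$ with marks at most $\ell$, $u\in B_\ell$ and $|u-v|>\ell$. Then $\mathbb EN=m:=m(\ell)$. Sorting pairs of edges by their number of common endpoints gives

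$$\mathbb EN^2\le m^2+4mg_\ell+2m\le m^2+6m.$$

Therefore $\varepsilon(\ell)\ge\mathbb P(N>0)\ge m/(m+6)$, and $m(\ell)\to0$. ∎

Given $s>0$, we measure a finite vertex set $V$ by

$$X(V)=\Big|\bigcup_{v\in V}B_s(v)\Big|\Big/|B_s| .$$

If $V$ contains $M$ points at mutual distance at least $2s$, then $X(V)\ge M$. Conversely, a maximal $ks$-separated subset of $V$ has at least $X(V)/(k+1)^d$ points.

The next lemma is a counting version of the sprinkling step of [GM]. Fix an RCM with finite intensity measure $\nu$, a finite set $F$ of added vertices, and a measurable target set $Z$. For $\kappa\in(0,1]$, let $U$ and $N_\kappa$ be independent Poisson processes of intensities $\bar\varphi_F\,\nu$ and $\kappa(1-\bar\varphi_F)\nu$, with the usual edges. Let $\mathcal R_\kappa$ be the set of vertices in $Z$ that lie in $N_\kappa$ or in a component of $U$ adjacent to $N_\kappa$.

Note that $\mathcal R_1$ has the law of the set of Poisson vertices in $Z$ connected to $F$. To see this, consider the last neighbour of $F$ on a connecting path.

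**Lemma 6.** *For $M,M'>0$,*
$$\mathbb P\big(X(\mathcal R_\kappa)<M\big)\le e\Big(\mathbb P\big(X(\mathcal R_1)<M'\big)+e^{-M'/M}\Big)^\kappa .$$

*Proof.* Let $\Pi$ be an independent Poisson process on $\mathbb R^d$ of intensity $1/(M|B_s|)$. Then $\mathbb Ee^{-X(\mathcal R_\kappa)/M}$ is the probability that no vertex of $\mathcal R_\kappa$ is within distance $s$ of $\Pi$.

Condition on $\Pi$ and on the graph on $U$. The event now says that no point of $N_\kappa$ has a certain property, which depends only on that point and its own edges to $U$. Its conditional probability is therefore $e^{-\kappa Y}$, where $Y$ does not depend on $\kappa$. By Jensen's inequality,

$$\mathbb Ee^{-X(\mathcal R_\kappa)/M}\le\big(\mathbb Ee^{-X(\mathcal R_1)/M}\big)^\kappa .$$

Markov's inequality finishes the proof. ∎

## 3. A uniform bound for truncated models

Assume the hypotheses of Theorem 1. Let $G_t(j,\ell)$ be the subgraph of $G_t$ formed by the vertices of mark at most $j$ and the edges of length at most $\ell$. Added vertices obey the same restriction on edge lengths.

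A *crossing at scale $r$* is a path inside $B_{3r}$ from $B_r$ to $B_{2r}^c$. Let $p_t(j,\ell;r)$ be the probability that $G_t(j,\ell)$ contains one. A path *travels* distance $\rho$ if it reaches distance at least $\rho$ from its first vertex. For $\ell\le r\le r'$, covering $B_{r'}$ by balls of radius $r$ gives

$$\mathbb P\big(\text{some path of }G_t(j,\ell)\text{ starts in }B_{r'}\text{ and travels }3r\big)\le C(r'/r)^d\,p_t(j,\ell;r).\tag{4}$$

**Proposition 7.** *For every $t_0<t_c$ there is $A_0$ such that $p_{t_0}(\ell,\ell;A\ell)\le1/A$ for all $\ell>0$ and $A\ge A_0$.*

Fix $t_1\in(t_0,t_c)$. Call $(t,\ell,A)$ *bad* if $p_t(\ell,\ell;A\ell)>1/A$. Since marks exceed 1, a bad triple has $\ell>1$.

**Proposition 8.** *For all sufficiently large $A$ the following holds, for every $t$ and $\ell$. If $(t,\ell,A)$ is bad and $te^{2/\log A}\le t_1$, then $(te^{1/\log A},\ell',A^2)$ is bad for some $\ell'\le\ell/2$.*

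*Proof of Proposition 7.* Suppose $(t_0,\ell,A)$ is bad, with $A$ so large that Proposition 8 applies and $t_0e^{2/\log A}\le t_1$. The step in Proposition 8 leaves $te^{2/\log A}$ unchanged, so it can be repeated indefinitely. This eventually gives a bad triple with $\ell\le1$, which is impossible. ∎

### Proof of Proposition 8

Choose $\lambda\in(1,2)$ and $\kappa\in(0,1)$ with

$$\lambda^d(1+600\kappa)\,t_1<t_c,\tag{5}$$

and put $\delta=\frac18e^{-\pi/(\lambda-1)}$. Let $H$ be the untruncated RCM with intensity $t_1$ and connection function $\varphi^+$. Set

$$L=\log A,\qquad n=\lceil L^3\rceil,\qquad t'=te^{1/L}.$$

Constants $c,C$ depend only on the model and on $t_1,\lambda,\kappa$. All $o(1)$ terms refer to $A\to\infty$ and are uniform in the remaining parameters.

Assume that $(t,\ell,A)$ is bad, but that

$$p_{t'}(\ell',\ell';A^2\ell')\le A^{-2}\quad\text{for all }\ell'\le\ell/2.\tag{6}$$

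We will construct an infinite cluster at a subcritical intensity.

#### Step 1. From crossings to two-point connections

**Claim.** *Let $\sigma\le t'$, $j\le\ell$ and $\sqrt A\,\ell\le r\le A\ell$. Suppose that $p_\sigma(j,\ell;r)\ge1/A$. Then there is $\rho\in[r/(2n),6r]$ such that, whenever $|y|=\rho$,*

$$\mathbb P\big((0,j)\leftrightarrow(y,j)\text{ in }G_{\sigma e^{1/L}}(j,\ell)\text{ inside }B_{6r}\big)\ge n^{-2}.\tag{7}$$

Put $\ell'=r/(20A^2)\le\ell/2$. By (4) and (6), outside an event of probability $CA^{-2}$, no path of $G_\sigma(\ell',\ell')$ starts in $B_{3r}$ and travels $3r/20$. With probability at least $1/(2A)$, this holds and $G_\sigma(j,\ell)$ also has a self-avoiding crossing at scale $r$.

Let $x$ be the first vertex of this crossing that has mark above $\ell'$ or is entered by an edge longer than $\ell'$. Define $y$ in the same way, starting from the other end. Both exist, and the two end segments, up to $x$ and $y$, stay within $3r/20+\ell\le r/4$ of their respective ends. So these segments are disjoint, and $|x-y|\ge r/2$.

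If $x$ has mark at most $\ell'$, record its predecessor as well; this too has mark at most $\ell'$. Do the same for $y$. By the choice of $Q$ and Lemma 5(ii), the mean number of such vertices or edges in $B_{3r}$ is at most $C(r/\ell')^d\le CA^{2d}$. The part of the crossing between $x$ and $y$ avoids the recorded predecessors. So Mecke gives

$$\frac1{2A}\le CA^{4d}\sup_{|x-y|\ge r/2}\tau_\sigma(x,y),$$

where $\tau$ refers to $G_\sigma(j,\ell)$ inside $B_{3r}$.

For large $A$, the supremum therefore exceeds $e^{-n/(4L)}$, and $r/(2n)>\ell$. Apply Lemma 4 with $D=r/2$ and $h=1/L$. It yields $u,v\in B_{3r}\times[1,j]$ with $|u-v|\ge r/(2n)$ and $\tau_{\sigma e^{1/L}}(u,v)>n^{-2}$. Raising both marks to $j$ and applying an isometry proves (7).

#### Step 2. A scale at which arms tend to continue

Let $\psi(r)$ be the probability that the added vertex $(0,\ell)$ is connected to $B_r^c$ in $G_{t'}(\ell,\ell)$. Apply Step 1 with $(\sigma,j,r)=(t,\ell,A\ell)$. Since $A\ell/(2n)-\ell\ge A^{3/4}\ell$, we obtain $\psi(A^{3/4}\ell)\ge n^{-2}$.

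Consider the radii $\sqrt A\,\ell\,n^{8i}$ for $0\le i\le I:=\lfloor L/(32\log n)\rfloor$. All are at most $A^{3/4}\ell$. For some consecutive pair, the ratio of the values of $\psi$ is at least $n^{-2/I}=1-O((\log L)^2/L)$. Hence there are $s$ and $S=n^8s$ in $[\sqrt A\,\ell,A^{3/4}\ell]$ with

$$\psi(S)\ge n^{-2},\qquad \psi(s)-\psi(S)\le L^{-1/2}\psi(s).\tag{8}$$

From now on $X$ is defined with this $s$. A *seed at $z$* is a finite set $V\subset B_{\delta S}(z)\times(\ell,\infty)$ with $X(V)\ge n^3$.

A seed contains $k=\lceil L^{1/4}/\psi(s)\rceil$ vertices that are $4s$-separated, because $k\le2L^{1/4}n^2\le5^{-d}n^3$. Lower their marks to $\ell$, and add each of them separately to $G_{t'}(\ell,\ell)$. The events that they connect to distance $s$ depend on disjoint balls, so they are independent. By (8),

$$\mathbb P(\text{none of them connects to distance }S)\le(1-\psi(s))^k+kL^{-1/2}\psi(s)=o(1).\tag{9}$$

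#### Step 3. An intermediate mark

A path from the origin to $B_S^c$ contains a crossing at scale $s$ made of Poisson vertices. So $p_{t'}(\ell,\ell;s)\ge n^{-2}>1/A$. The function $j\mapsto p_{t'}(j,\ell;s)$ vanishes at $j=1$, and it is continuous because $Q$ has no atoms. Choose $j\le\ell$ with

$$p_{t'}(j,\ell;s)=1/A .$$

This choice has two consequences.

**(H1)** By (4), with probability at least $1-Cn^{8d}/A=1-o(1)$, every path of $G_{t'}(\ell,\ell)$ that starts in $B_S$ and travels $3s$ contains a vertex of mark above $j$.

**(H2)** Step 1 applies with $(\sigma,j,r)=(t',j,s)$. Since $t'e^{1/L}\le t_1$, the bound (7) holds in $G_{t_1}(j,\ell)$ inside $B_{6s}$, for some $\rho\in[s/(2n),6s]$.

#### Step 4. Two moves

Let $w$ be any point with $|w|=S/4$. Put

$$Z_1(w)=B_{\delta S/2}(w)\times(j,\infty),\qquad Z_2(w)=B_{\delta S}(w)\times(\ell,\infty).$$

For a finite set $V$ of added vertices, let $\mathcal R(V,Z)$ be the set of Poisson vertices in $Z$ connected to $V$ in $H$ inside $B_S$.

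**Move 1.** *If $V$ is a seed at $0$, then $X(\mathcal R(V,Z_1(w)))\ge n^7$ with probability $1-o(1)$.*

First work in $G_{t'}(\ell,\ell)$ inside $B_S$, with the marks of $V$ lowered to $\ell$. Choose a $\delta S/8$-dense set $w_1,\dots,w_J$ in the sphere of radius $S/4$, where $J$ depends only on $d$ and $\delta$. Let $E_i$ be the event that the vertices of $Z_1(w_i)$ connected to $V$ form a set with $X\ge n^7$.

By (9), with probability $1-o(1)$ there is a path from $V$ to $B_{S/2}^c$ and the event in (H1) holds. Stop the path when it first leaves $B_{S/2}$. Its first vertex outside $B_{S/4}$ lies in some $B_{\delta S/4}(w_i)$, and afterwards the path leaves $B_{\delta S/2}(w_i)$.

Between these two balls there are $\lfloor\delta n^8/28\rfloor$ concentric shells of width $5s$, separated by gaps of width $2s$. Each shell contains a subpath that travels $5s-2\ell\ge3s$, and hence a vertex of mark above $j$. These vertices are $2s$-separated, so $E_i$ occurs.

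Thus $\mathbb P(\bigcup_iE_i)=1-o(1)$. By Harris, $\prod_i\mathbb P(E_i^c)=o(1)$. So some $i$, depending on $V$, has $\mathbb P(E_i)=1-o(1)$.

We now turn the direction $w_i$ into $w$. Let $O_\theta$ denote rotation by the angle $\theta$ in a plane containing $w_i$ and $w$, oriented so that $O_{\theta_0}w_i=w$ with $\theta_0\in[0,\pi]$. Define

$$\Phi(x)=O_{g(|x|)}\,x,$$

where $g=0$ on $[0,\delta S]$, $g=\theta_0$ on $[S/8,\infty)$, and $g(r)$ is affine in $\log r$ in between.

The map $\Phi$ rotates each sphere about $0$, so it is a volume-preserving bijection that preserves $B_S$. Its Lipschitz constant is at most

$$1+\sup_r r|g'(r)|\le1+\frac{\pi}{\log(1/(8\delta))}=\lambda .$$

It fixes $V$ and maps $Z_1(w_i)$ rigidly onto $Z_1(w)$. The deformation coupling proves Move 1.

**Move 2.** *If $V\subset Z_1(w)$ and $X(V)\ge n^6$, then $X(\mathcal R(V,Z_2(w)))\ge cn^4$ with probability $1-o(1)$.*

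Select at least $27^{-d}n^6$ vertices of $V$ that are $26s$-separated. Consider one of them, located at $x$. By (H2) and dilation, for every $y$ with $\rho\le|y-x|\le\lambda\rho$, the vertices $(x,j)$ and $(y,j)$ are connected with probability at least $n^{-2}$, through vertices of $H$ in $B_{12s}(x)$ with marks at most $j$.

The vertices with marks above $\ell$ are independent of those with marks at most $j$. Their mean number in this annulus is at least $c(\rho/\ell)^d\ge1$, since $\rho/\ell\ge\sqrt A/(2n)$. Condition on them, choose one, and use monotonicity in the marks. With probability at least $n^{-2}/2$, our vertex is connected inside $B_{12s}(x)$ to a vertex of mark above $\ell$.

These events are independent for the selected vertices. The vertices they produce are $2s$-separated and lie in $Z_2(w)$. Binomial concentration proves Move 2.

#### Step 5. Renormalisation

Use the square grid $\frac S4\mathbb Z^2\times\{0\}^{d-2}$. Call the vertices of $H$ *base vertices*. For each oriented grid edge $(z,w)$, take two further independent Poisson processes of intensity $\kappa t_1\,dx\,Q(da)$ on $B_S(z)$. Call these *layers*. Take one additional initial layer on $B_S$, and join all vertices according to $\varphi^+$.

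Each location is covered by at most $64\cdot4\cdot2+1<600$ layers. By (5), the resulting graph almost surely has no infinite cluster.

We grow a finite set $F$ of discovered vertices, starting with the initial layer. With positive probability this layer contains a seed at $0$. Condition on such an outcome.

A *round* uses an unused layer, on a ball $\Lambda=B_S(z)$. First add to $F$ the vertices of that layer adjacent to the current $F$. Then repeatedly add all base vertices in $\Lambda$ adjacent to $F$, until there are no more.

Consider the start of a round, and condition on the past. By exploration, the undiscovered base vertices form a Poisson process. Its intensity at $v$ is $t_1\prod_u(1-\varphi^+(u,v))$, where $u$ ranges over the vertices of $F$ whose neighbours have already been sought at the location of $v$. Unexamined pairs are independent.

It follows that the undiscovered base vertices in $\Lambda$ with no neighbour in $F$ form a Poisson process of intensity exactly $t_1\bar\varphi^+_F$. The new layer is independent of them. These are the processes $U$ and $N_\kappa$ of Lemma 6. So, for any target $Z$, the round discovers a set with the law of $\mathcal R_\kappa$.

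Suppose $F$ contains a seed at $z$, and let $w$ be a neighbouring grid site. To *test* $(z,w)$, perform two rounds with the two layers of this edge. We apply the moves translated by $z$, noting that they remain valid when $V$ is enlarged to $F$.

* By Move 1 and Lemma 6 with $(M,M')=(n^6,n^7)$, the first round discovers a subset of $Z_1(w)$ with $X\ge n^6$, with conditional probability $1-o(1)$.
* By Move 2 and Lemma 6 with $(M,M')=(n^3,cn^4)$, the second round then discovers a seed at $w$, with conditional probability $1-o(1)$.

Declare $0$ reached. Successively test untested edges from reached sites to unreached sites, and declare $w$ reached when its test yields a seed. For large $A$, each test succeeds with conditional probability at least $3/4$. So the reached set dominates the cluster of the origin in bond percolation on $\mathbb Z^2$ with parameter $3/4$, and it is infinite with positive probability.

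In that case infinitely many vertices are discovered. Each is connected to one of the finitely many initial vertices, so there is an infinite cluster. This contradiction proves Proposition 8. ∎

## 4. Proofs of Theorem 1 and Corollary 2

Fix $t<t_c$ and write $p(r)=p_t(\infty,\infty;r)$. Take $A_0\ge4$ from Proposition 7. By Lemma 5(i),

$$\mathbb P_t(B_r\leftrightarrow B_{2r}^c)\le p(r)+C\varepsilon(r).\tag{10}$$

*Proof of Theorem 1(a).* By Proposition 7 and Lemma 5(i), the vertices with marks at most $r/A_0$ form a crossing at scale $r$ with probability at most $1/4+o(1)$ as $r\to\infty$. Independently, $B_{3r}$ contains no vertex of larger mark with probability $\exp(-t|B_3|A_0^d)$. So there is $c_0>0$ with

$$p(r)\le1-c_0\quad\text{for all large }r.\tag{11}$$

Fix an integer $k$ and put $r_i=6^{i-k}r/2$. Add a vertex of any mark at the origin. Suppose it starts a path that travels $r/2$ and has no edge longer than $r_0/2$. For each $0\le i<k$, this path contains a crossing at scale $r_i$ inside $B_{3r_i}\setminus B_{r_i/2}$. These annuli are disjoint. By (11), for large $r$ such a path exists with probability at most $(1-c_0)^k$.

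Now fix $A\ge A_0$. With probability tending to 1, no edge in $B_{3r}$ is longer than $\min(r/A,r_0/2)$. On this event, a crossing at scale $r$ either lies in $G_t(r/A,r/A)$ or contains a vertex of mark above $r/A$. Such a vertex is at distance at least $r/2$ from one end of the crossing. Proposition 7 and Mecke give

$$\limsup_{r\to\infty}p(r)\le\frac1A+t|B_3|A^d(1-c_0)^k .$$

Let $k\to\infty$, then $A\to\infty$, and use (10). ∎

*Proof of Theorem 1(b).* We follow Gouéré [Go]. A crossing at scale $10r$ with no edge longer than $r$ travels $3r$ from each of its ends. By covering, it produces two translated crossings at scale $r$ in disjoint balls, chosen from a bounded number of possibilities. Therefore

$$p(10r)\le Cp(r)^2+C\varepsilon(r).$$

Since $p(r)\to0$, we have $p(10r)\le\frac12 10^{-\alpha}p(r)+C\varepsilon(r)$ for large $r$. So $I(T)=\int_1^Tr^{\alpha-1}p(r)\,dr$ satisfies $I(10T)\le C+I(T)/2$, and is bounded. By (10), for every $t<t_c$,

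$$\int_1^\infty r^{\alpha-1}\,\mathbb P_t(B_r\leftrightarrow B_{2r}^c)\,dr<\infty .$$

Choose $t''\in(t,t_c)$ and obtain $G_{t''}$ by adding independent vertices to $G_t$. With positive probability there is an extra vertex in $B_1$, and its mark has law $Q$. Hence, for $r\ge1$,

$$\mathbb P_t(\mathscr C\not\subset B_{3r})\le C\,\mathbb P_{t''}(B_r\leftrightarrow B_{2r}^c).$$

This proves the diameter bound. The volume bound follows from the Poisson tail estimate

$$\mathbb P_t\big(|\mathscr C|>1+2t|B_{3r}|\big)\le\mathbb P_t(\mathscr C\not\subset B_{3r})+e^{-cr^d}.\qquad∎$$

*Proof of Corollary 2.* Consider an edge longer than $r$ with an endpoint in $B_r$. Its larger ball has radius $\rho>r/2$ and centre in $B_{4\rho}$. Thus

$$\varepsilon(r)\le C\,\mathbb E[R^d;\,R>r/2].$$

So $\mathbb ER^d<\infty$ implies (L), and $\mathbb ER^{2d}<\infty$ implies the hypothesis of Theorem 1(b) with $\alpha=d$. This proves (a) and $\bar t_T=t_c$.

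Let $\hat\Lambda$ be the set of $t>0$ for which the probability that the union of the balls connects $\partial B_r$ to $\partial B_{2r}$ tends to 0. With probability tending to 1, no ball of radius above $r/10$ meets $B_{3r}$. So by (4), this connection probability is at most $Cp(r/5)+o(1)$, and $(0,t_c)\subset\hat\Lambda\subset(0,t_c]$. In particular, (a) also holds for the occupied-set definition of $\hat t$ used in [DRT, DT].

By [GT, Theorem 1], $\hat\Lambda$ is open, so $t_c\notin\hat\Lambda$. By [GT, Theorem 3], if $\mathbb ER^{2d}<\infty$, the mean number of balls in the occupied component of the origin is finite exactly for $t\in\hat\Lambda$. These balls all belong to $\mathscr C$. Hence $\mathbb E_{t_c}|\mathscr C|=\infty$. ∎

## 5. Proof of Theorem 3

We use the ghost field of Aizenman and Barsky [AB]. Declare each vertex a ghost independently with probability $\gamma$. Let

$$M_a(t,\gamma)=1-\mathbb E_t(1-\gamma)^{|\mathscr C_a|}$$

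be the probability that $\mathscr C_a$ contains a ghost. Write $M^*$ for its essential supremum and $\bar M$ for its $Q$-average. As $\gamma\downarrow0$, we have $M_a/\gamma\uparrow\mathbb E_t|\mathscr C_a|$ and $\bar M\downarrow\theta(t):=\mathbb P_t(|\mathscr C|=\infty)$.

**Comparison of marks.** Consider a shortest path to a ghost. Either it has fewer than $n$ steps, or its first $n$ steps form a chordless path whose endpoint reaches a ghost without using the earlier vertices. By Mecke,

$$M_a\le\gamma\sum_{i<n}(tD^*)^i+t^n\int d_\varphi^{[n]}(a,b)\,M_b\,Q(db).$$

By (2), for large $K$ the last term is at most $t^nK\bar M+M^*/2$. Since $\gamma\le\bar M$, we obtain

$$M^*\le\Delta(t)\bar M,\qquad\text{and hence}\qquad c^*(t):=\operatorname{ess\,sup}_a\mathbb E_t|\mathscr C_a|\le\Delta(t)\,\mathbb E_t|\mathscr C|,\tag{12}$$

where $\Delta$ is locally bounded and does not depend on $\gamma$.

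**A differential inequality.** Suppose $M^*(t,\gamma)\le\eta$. Restrict the model to a bounded region, and join all ghosts to an auxiliary vertex $y$. Put $x=(0,a)$ and $M=\mathbb P(x\leftrightarrow y)$, and define $u_0,\dots,u_N$ as in Lemma 4. On $\{x\leftrightarrow y\}$ there are two cases.

* The edge $u_Ny$ is the only path from $u_N$ to $y$. Then the cluster of $x$ has exactly one ghost, an event of probability $\gamma\partial_\gamma M$.
* There are two internally disjoint paths from $u_N$ to $y$.

For the second case, fix a candidate $u$ for $u_N$. As in Lemma 4, condition on $K_x$ and its edges to $u$ and $y$. Let $\pi$ be the conditional probability that $u\leftrightarrow y$ off $K_x$, so that $\pi\le\eta$ for almost every $u$. Let $\pi'\le\pi$ be the same probability without the edge $uy$. By BK, a double connection has conditional probability at most $\gamma\pi'+(1-\gamma)\pi'^2=\pi'\pi\le\eta\pi$.

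Summing over $u$, the second case has probability at most $\eta\,\mathbb E[N+1;\,x\leftrightarrow y]$. Thus, for almost every $a$,

$$M\le\gamma\partial_\gamma M+\eta\,(M+t\partial_tM).$$

The same inequality holds at all smaller $t$ and $\gamma$. Integrate it along $z\mapsto(te^{-\eta z},\gamma e^{-z})$ for $0\le z\le\log4$, and let the region increase to $\mathbb R^d$. This gives

$$M^*(4^{-\eta}t,\gamma/4)\le4^{\eta-1}\eta .$$

**Iteration.** Suppose $\eta_0=M^*(t,\gamma)\le1/2$, and define $\eta_{k+1}=4^{\eta_k-1}\eta_k$. Then $\eta_k\le2^{-k}\eta_0$, so $\sum_k\eta_k\le2\eta_0\le1$. Consequently

$$M^*(16^{-\eta_0}t,\,4^{-k}\gamma)\le\eta_k\le4^{1-k}\eta_0 .$$

Dividing by $4^{-k}\gamma$ and letting $k\to\infty$ shows that $c^*(16^{-\eta_0}t)<\infty$. Now use (12) and let $\gamma\downarrow0$ to get

$$t_T\ge16^{-\Delta(t)\theta(t)}\,t\qquad\text{whenever }\Delta(t)\theta(t)<1/2 .$$

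Taking $t<t_c$ proves $t_T=t_c$. Taking $t>t_c$ proves

$$\theta(t)\ge\Delta(t)^{-1}\min\{1/2,\ \log_{16}(t/t_c)\}.$$

Here $t_c>0$ because $D^*<\infty$.

**Divergence of the mean cluster size.** Obtain $G_{t+h}$ by adding independent vertices to $G_t$, and cut a self-avoiding path at these extra vertices. With $\nu=dx\,Q(da)$, Mecke and BK (applied in bounded regions, then passed to the limit) give

$$\tau_{t+h}(x,y)\le\sum_{k\ge0}h^k\int\tau_t(x,z_1)\cdots\tau_t(z_k,y)\,\nu^k(dz).$$

For almost every $x$ we have $\int\tau_t(x,y)\,\nu(dy)\le c^*(t)/t$. So $c^*(t+h)<\infty$ whenever $hc^*(t)<t$. Hence $c^*(t)\ge t/(t_c-t)$ for $0<t<t_c$, and (12) gives

$$\mathbb E_t|\mathscr C|\ge\frac{t}{\Delta(t)(t_c-t)} .$$

By monotonicity, $\mathbb E_{t_c}|\mathscr C|=\infty$. ∎
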